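\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constants}[thm]{Constants}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
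\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\title[Quantitative differentiation and PI]{Quantitative differentiation characterises the regular subsets of spaces with Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Ahlfors $d$-regular metric space lies inside an Ahlfors $d$-regular space with a Poincar\'e inequality if and only if its $\ell^q$-valued Lipschitz maps satisfy a weak Dorronsoro theorem, where $q\in(1,\infty)$ is any exponent with $q\ge d$. Both properties are equivalent to having big pieces of PI spaces. For $d>2$ the range of $q$ is sharp, and real-valued functions do not suffice. As a special case, every uniformly rectifiable metric space is contained in a uniformly rectifiable space with a $(1,1)$-Poincar\'e inequality.
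\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Heinonen and Koskela \cite{HK}, a doubling measure and a Poincar\'e inequality have been the standard hypotheses for first-order calculus on metric spaces. We shall be concerned with the Ahlfors regular case. Fix a real number $d\ge1$, and let $\mu$ denote the $d$-dimensional Hausdorff measure of the space under discussion. We call a metric space $X$ \emph{$d$-regular} if it is complete, has more than one point, and satisfies
\[
C_0^{-1}r^d\le\mu(B(x,r))\le C_0r^d\qquad\text{for }x\in X,\ 0<r<\diam X.
\]

\begin{defn}
Let $1\le p<\infty$. A $d$-regular space supports a \emph{$(1,p)$-Poincar\'e inequality}, or is a \emph{$p$-PI space}, if there are $C,\lambda\ge1$ such that
\[
\fint_B|u-u_B|\,d\mu\le Cr_B\Big(\fint_{\lambda B}(\Lip u)^p\,d\mu\Big)^{1/p}
\]
for all balls $B$ and locally Lipschitz functions $u$. Here $\Lip u$ is the upper pointwise Lipschitz constant. A \emph{PI space} is a $p$-PI space for some $p$.
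\end{defn}

By \cite{Ke03} this agrees with the definition by upper gradients. Cheeger \cite{Ch99} proved Rademacher's theorem on PI spaces, and Cheeger and Kleiner \cite{CK} extended it to targets with the Radon--Nikodym property. In the other direction, Bate and Li \cite{BL} and Eriksson-Bique \cite{EB} showed that a space on which this vector-valued theorem holds is covered, up to a null set, by countably many subsets of PI spaces.

The quantitative form of Rademacher's theorem is due to Dorronsoro \cite{Do}. It implies that a Lipschitz function on $\R^n$ is nearly affine on all balls outside a Carleson set. Among $d$-regular subsets of $\R^n$, this property characterises uniform rectifiability, by David and Semmes \cite{DS} and Merlo \cite{Me}. Azzam \cite{Az} showed that a $(1,d)$-Poincar\'e inequality on such a set implies uniform rectifiability. Hyde, Villa and Violo \cite{HVV} recently showed that a bounded uniformly rectifiable set in $\R^n$ is contained in a $d$-regular $1$-PI subset of $\R^{n+1}$. They motivate this result by asking whether general PI spaces carry a suitable Dorronsoro theorem, and whether such a theorem in turn gives a Poincar\'e inequality.

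We answer these questions for regular metric spaces. A Dorronsoro theorem passes to regular subsets, which may be disconnected, so the most it can give is a PI space \emph{containing} $X$. We also need a substitute for affine maps. Following Keith \cite{Ke04}, we use the property that an affine function has the same slope on all balls. The \emph{slope} of a real function $f$ on a ball $B$ is
\[
s_f(B)=\frac{\osc_Bf}{r_B}=\frac{\sup_Bf-\inf_Bf}{r_B}.
\]

\begin{defn}\label{d:QD}
Let $V$ be a Banach space. A map $F\colon X\to V$ is \emph{$(K,\ve)$-quasi-affine} on $B(x,r)$ if
\[
s_{\xi\circ F}(B')\le K\,s_{\xi\circ F}(B'')+\ve
\]
for all $\xi$ in the unit ball of $V^*$ and all balls $B',B''$ with centres in $B(x,r)$ and radii in $[\ve r,r]$.

A $d$-regular space $X$ has \emph{quantitative differentiation in $V$} if there are constants $K$ and $M(\ve)$, $0<\ve<1$, such that the following holds for every $1$-Lipschitz $F\colon X\to V$, $z\in X$ and $R>0$. The set of $(x,r)$ with $x\in B(z,R)$ and $r<\min\{R,\diam X\}$ for which $F$ is not $(K,\ve)$-quasi-affine on $B(x,r)$ has outer measure at most $M(\ve)R^d$ with respect to $d\mu\,dr/r$.
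\end{defn}

This is a weak Dorronsoro theorem which needs no coordinates. Suppose that $X$ has Lipschitz coordinates $\varphi\colon X\to\R^n$ with $s_{a\cdot\varphi}(B)\gtrsim|a|$ for all $a\in\R^n$ and all balls with $r_B<\diam X$, as Euclidean spaces and Carnot groups do. Then a map which is uniformly close to an affine function of $\varphi$ on $B(x,2r)$ is quasi-affine on $B(x,r)$. Hence a Dorronsoro estimate in terms of $\varphi$ implies quantitative differentiation.

\begin{defn}
A $d$-regular space $X$ has \emph{big pieces of $p$-PI spaces} if there is $\theta>0$ such that each ball of radius $r<\diam X$ contains a compact set $E$ with $\mu(E)\ge\theta r^d$ which admits a bi-Lipschitz embedding into a $d$-regular $p$-PI space $Y$. The space $Y$ may depend on the ball, but the bi-Lipschitz, regularity and Poincar\'e constants may not.
\end{defn}

Our main result is the following.

\begin{thm}\label{t:main}
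For a $d$-regular metric space $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is isometric to a subset of a $d$-regular $p$-PI space, for some $p$.
\item $X$ has big pieces of $p$-PI spaces, for some $p$.
\item $X$ has quantitative differentiation in $\ell^q$ for every $q\in(1,\infty)$.
\item $X$ has quantitative differentiation in $\ell^q$ for some $q\in(1,\infty)$ with $q\ge d$.
\end{enumerate}
Moreover, \textup{(1)} and \textup{(2)} are equivalent for each fixed $p\in[1,\infty)$. All implications are quantitative.
\end{thm}

A $d$-regular metric space is \emph{uniformly rectifiable} if $d$ is an integer and the space has big pieces of Lipschitz images of subsets of $\R^d$ \cite{BHS}. By Schul's theorem \cite{Schul} the pieces can be taken bi-Lipschitz, so (2) holds with $p=1$. Our construction then gives a metric counterpart of the theorem of \cite{HVV}.

\begin{cor}\label{c:UR}
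Every uniformly $d$-rectifiable metric space embeds isometrically into a uniformly $d$-rectifiable space which supports a $(1,1)$-Poincar\'e inequality.
\end{cor}

In contrast with the Euclidean situation, real-valued functions are not enough in (4). This remains so even if they satisfy Dorronsoro's square function estimate with respect to one global coordinate.

\begin{thm}\label{t:sharp}
For every $d>2$ there are a compact $d$-regular space $X$ and a $1$-Lipschitz function $t\colon X\to\R$, with $s_t(B)\ge1/4$ whenever $r_B\le\diam X$, such that the following hold.
\begin{enumerate}
\item Let $1<q<d$ and $\bar q=\max\{q,2\}$. For a $1$-Lipschitz map $F\colon X\to\ell^q$ put
\[
\Omega_F(x,r)^{\bar q}=\inf_{v,w\in\ell^q,\ \|v\|\le1}\ \fint_{B(x,r)}\Big(\frac{\|F-tv-w\|}{r}\Big)^{\bar q}d\mu.
\]
Then $\int_0^R\int_{B(z,R)}\Omega_F(x,r)^{\bar q}\,d\mu(x)\,dr/r\le C(d,q)R^d$ for $z\in X$ and $R\le\diam X$. In particular, $X$ has quantitative differentiation in $\ell^q$ and in $\R$.
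\item $X$ has no bi-Lipschitz embedding into a $d$-regular PI space.
\end{enumerate}
\end{thm}

For $d\le2$, Theorem \ref{t:main} shows that Hilbert space is a sufficient target. We do not decide whether $\R$ suffices in that range.

\subsection{Remarks on the literature}
The closest results are \cite{HVV} and \cite{BL,EB}. The construction in \cite{HVV} uses Euclidean cubes and Lipschitz graphs and stays in $\R^{n+1}$, whereas our enveloping space is abstract. The results of \cite{BL,EB} concern general measures, but give countably many PI spaces with uncontrolled constants. Theorem \ref{t:main} puts all of $X$ into one.

Quantitative harmonic approximation of real functions on PI spaces is due to Cheeger \cite{Ch12}. Hyde \cite{Hy} proved a square function version on $2$-PI spaces and a Dorronsoro theorem on RCD spaces. Our proof that (1) implies (3) starts from Cheeger's monotone energy.

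Differentiability spaces which are not PI rectifiable were found by Schioppa \cite{Sch} and by Bate and Wald \cite{BW}, the latter using the shortcuts of Le Donne, Li and Rajala \cite{LLR}. In the examples of \cite{BW}, almost everywhere differentiability in $\ell^q$ holds for $2\le q<d$ and fails for $q>d$. The space in Theorem \ref{t:sharp} is a variant of theirs, and what we add is the Dorronsoro estimate. For the relation between \cite{Me} and differentiability spaces, see \cite{Ba26}.

\subsection*{Outline of the proof}
We reduce (1) to finding a \emph{scaffold}. This is a Carleson family of cubes of $X$ which contains a whole fine generation and which, viewed as a graph, has a Poincar\'e inequality. In Section \ref{s:envelope} we replace its vertices and edges by copies of a Laakso space and pass to a limit. The graph is part of a hyperbolic filling \cite{BP}, and a related graph is used in the thickening construction of \cite{EB}. Separating the bridges in extra dimensions and taking a limit of finite constructions are ideas from \cite{HVV}.

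In Section \ref{s:BP} we obtain scaffolds from big pieces. Different pieces may have unrelated geometry, so we join them along Cantor sets of dimension greater than $d-1$. These are thin enough for a Carleson condition and thick enough to preserve the exponent $p$, even when $p=1$.

The main step, in Section \ref{s:greedy}, is to obtain scaffolds from (4). It would not do to repair every ball on which the Poincar\'e inequality fails. For example, it fails at arbitrarily many scales on a row of vertical segments whose length and spacing are equal and tiny, although one generation of bridges repairs them all. We therefore work from fine scales to coarse ones. A cube is selected only if some function oscillates on it while being almost constant near most of the cubes selected before. If there were too many selected cubes, these functions could be cut off and placed in separate coordinates of $\ell^q$, contradicting (4). Superposing functions of small slope goes back to \cite{Ba15,BL}. The condition $q\ge d$ makes the cut-offs cheap. A Lipschitz truncation argument in the spirit of \cite{KZ} then yields a Poincar\'e inequality; compare the self-improvement results in \cite{EB}.

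Section \ref{s:QD} shows that (1) implies (3), and Section \ref{s:example} proves Theorem \ref{t:sharp}.

\subsection*{Statement on AI} This article was written by an AI system.

\section{Preliminaries}

\subsection{Notation}
All distances are written $|x-y|$. Balls are closed and come with a centre and a radius. The mean of $u$ over $E$ is $u_E$. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants may depend on $d$ and on the constants in the hypotheses, but never on the depth of a scaffold.

\subsection{Poincar\'e inequalities}
We use three known facts.
\begin{itemize}
\item[(P1)] A complete pointed measured Gromov--Hausdorff limit of complete spaces with uniform doubling and $(1,p)$-Poincar\'e constants supports a $(1,p)$-Poincar\'e inequality, quantitatively \cite{Ch99,Ke03}.
\item[(P2)] On a $d$-regular $p$-PI space with $p>d$, after enlarging $\lambda$, we have $s_u(B)\lesssim(\fint_{\lambda B}(\Lip u)^p)^{1/p}$ \cite[Theorem 5.1]{HaK}.
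\item[(P3)] On a PI space $Z$ there is a linear map $f\mapsto\mathbf Df$ from Lipschitz functions to $L^\infty(Z;\R^{N_0})$ with $|\mathbf Df|\sim\Lip f$ almost everywhere. The number $N_0$ is bounded in terms of the constants of $Z$ \cite{Ch99}.
\end{itemize}

\subsection{Christ--David cubes}
Let $X$ be $d$-regular, $\varrho=1/1000$ and $c_0=1/500$. A \emph{system of cubes} $\cD=\bigcup_k\cD_k$ is a nested sequence of Borel partitions of $X$ in which each $Q\in\cD_k$ has a centre $x_Q$ with
\[
B(x_Q,c_0\ell(Q))\subseteq Q\subseteq B_Q:=B(x_Q,\ell(Q)),\qquad\ell(Q):=5\varrho^k.
\]
Cubes remember their generation, and within one system $R\subseteq Q$ means that $R$ is $Q$ or a descendant of $Q$. If $X$ is bounded, we start from the last generation with $c_0\ell(Q)\ge\diam X$, which consists of $X$ alone. Thus $\mu(Q)\sim\ell(Q)^d$. As in \cite{Chr}, the inner balls force small boundaries: for some $\beta>0$,
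\begin{equation}\label{e:boundary}
\mu\{x\in Q:\dist(x,X\setminus Q)\le\tau\ell(Q)\}\lesssim\tau^\beta\mu(Q),\qquad0<\tau<1.
\end{equation}
By \cite[Theorem 4.1]{HyK} there are boundedly many \emph{adjacent systems} such that every ball of radius $r$ lies in a cube $Q$ of one of them with $r'\le\ell(Q)\le C_1r'$, where $r'=\min\{r,\diam X\}$.

Fix one system $\cD$. We give it a metric and a measure by setting
\[
D(Q,R)=|x_Q-x_R|+\ell(Q)+\ell(R)\quad(Q\ne R),\qquad m(\cC)=\sum_{Q\in\cC}\ell(Q)^d.
\]
Two cubes are \emph{$A$-neighbours} if $D(Q,R)\le A\min\{\ell(Q),\ell(R)\}$. Each cube has boundedly many $A$-neighbours. We put $A_0=10^4$, so that a cube and its parent are $A_0$-neighbours. A family $\cC$ is \emph{$M$-Carleson} if $m\{R\in\cC:R\subseteq Q\}\le M\ell(Q)^d$ for all $Q$. Up to constants, this says that the cubes of $\cC$ of size at most $r$ centred in any ball of radius $r$ have mass $\lesssim Mr^d$.

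\begin{lem}\label{l:carleson}
The following families are Carleson, quantitatively.
\begin{enumerate}
\item The $A$-neighbours of the cubes of a Carleson family.
\item Given $E\subseteq X$, the cubes $Q$ such that $AB_Q$ meets $E$ and contains a point at distance at least $\ell(Q)/A$ from $E$.
\item A family $\cC$ for which there is $N\ge2$ such that, for every cube $Q$, the points lying in at least $N$ cubes $R\in\cC$ with $R\subseteq Q$ have measure at most $\mu(Q)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. In (2), take the ball of radius $\ell(Q)/2A$ about the given point. On it $\dist(\cdot,E)\sim_A\ell(Q)$, so these balls have bounded overlap. In (3), iteration shows that the points in at least $jN$ such cubes have measure at most $2^{-j}\mu(Q)$.
\end{proof}

\subsection{Scaffolds}
Let $\cD_{\le n}=\bigcup_{k\le n}\cD_k$ and $\cD_n\subseteq\cC\subseteq\cD_{\le n}$. For $u\colon\cC\to\R$, $Q\in\cC$ and $P\in\cD_{\le n}$, set
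\begin{align*}
\nabla_Au(Q)&=\max\{|u(Q)-u(R)|/\ell(Q):R\in\cC\text{ is an $A$-neighbour of }Q\},\\
\cE_Au(P)&=\Big(\ell(P)^{-d}\sum_{Q\in\cC,\ D(P,Q)\le A\ell(P)}\nabla_Au(Q)^p\,\ell(Q)^d\Big)^{1/p}.
\end{align*}

\begin{defn}
Let $A\ge A_0$. The family $\cC$ is a \emph{$(p,A)$-scaffold of depth $n$} if it is $A$-Carleson and every $u\colon\cC\to\R$ has an extension $\tilde u\colon\cD_{\le n}\to\R$ with
\begin{equation}\label{e:scaffold}
|\tilde u(P)-\tilde u(P')|\le A\,\ell(P)\,\cE_Au(P)\qquad\text{for all $A_0$-neighbours }P,P'\in\cD_{\le n}.
\end{equation}
\end{defn}

These conditions weaken as $A$ grows. Also, if $P,P'$ are $C$-neighbours, then $\cE_Au(P')\lesssim_C\cE_{A'}u(P)$ for some $A'=A'(A,C)$. When verifying \eqref{e:scaffold} we may therefore enlarge $A$ a bounded number of times.

\section{The enveloping space}\label{s:envelope}

\begin{prop}\label{p:envelope}
Suppose that a $d$-regular space $X$ has $(p,A)$-scaffolds $\cC_n$ of arbitrarily large depth $n$. Then $X$ is isometric to a subset of a $d$-regular $p$-PI space $Z$. If $X$ is uniformly rectifiable, $Z$ can be chosen uniformly rectifiable.
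\end{prop}

\subsection{Blocks and bridges}
Let $L$ be a compact geodesic $d$-regular $1$-PI space of diameter $1$. Such spaces exist by \cite{La}, and for integer $d$ we take a Euclidean cube. Let $L^0,L^1$ be the balls of radius $1/4$ about two points at distance $1$, and put
\[
\chi=\frac{\dist(\cdot,L^0)}{\dist(\cdot,L^0)+\dist(\cdot,L^1)}.
\]
This function is Lipschitz, $\chi\sim\dist(\cdot,L^0)$ and $1-\chi\sim\dist(\cdot,L^1)$. As $L$ is geodesic,
\begin{equation}\label{e:thick}
\mu(L^i\cap B(z,r))\gtrsim r^d\qquad\text{for }z\in L^i,\ r\le1.
\end{equation}

Embed $X$ and $L$ isometrically in $\ell^\infty$, with $0\in L$. We work in $\ell^\infty\oplus\ell^1(\cD)\oplus\ell^\infty$ with the sum norm, and regard $X$ as a subset of the first summand. For a cube $Q$ let
\[
\Phi_Q(z)=(x_Q,\ell(Q)e_Q,\ell(Q)z),\qquad L_Q=\Phi_Q(L).
\]
For each unordered pair of distinct $A$-neighbours, choose an order $Q,R$ and let
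\[
\Phi_{QR}=(1-\chi)\Phi_Q+\chi\Phi_R,\qquad L_{QR}=\Phi_{QR}(L).
\]
We call these sets \emph{blocks}. The block $L_Q$ has the \emph{label} $Q$, and $L_{QR}$ has the labels $Q$ and $R$. Each cube labels boundedly many blocks.

\begin{lem}\label{l:blocks}
Let $\Sigma,\Sigma'$ be distinct blocks having labels $Q,Q'$ respectively. Let $y\in\Sigma$, $y'\in\Sigma'$ and $r=|y-y'|$.
\begin{enumerate}
\item $\Sigma$ is uniformly bi-Lipschitz to $L$ rescaled by $\ell(Q)$, and $|y-x_Q|\sim\dist(y,X)\sim\ell(Q)$.
\item If $\Sigma,\Sigma'$ have no common label, then $r\sim D(Q,Q')$. In particular, the blocks have bounded overlap.
\item If $Q$ is a common label, then $\mu(\Sigma\cap L_Q\cap B(y,Cr))\gtrsim r^d$.
\end{enumerate}
\end{lem}

\begin{proof}
The middle coordinate of $y$ has norm comparable to $\ell(Q)$ and is supported on the labels of $\Sigma$. This gives the last claim in (1), and then (2) by the triangle inequality.

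The map $\Phi_{QR}$ is $C\ell(Q)$-Lipschitz. Its middle coordinate gives $\ell(Q)|\chi(z)-\chi(z')|\le|\Phi_{QR}(z)-\Phi_{QR}(z')|$. Its last coordinate is $a(z)z$, with $a=(1-\chi)\ell(Q)+\chi\ell(R)\sim\ell(Q)$, and
\[
a(z)|z-z'|\le|a(z)z-a(z')z'|+|a(z)-a(z')|\lesssim|\Phi_{QR}(z)-\Phi_{QR}(z')|.
\]
This proves (1).

In (3) we have $r\lesssim\ell(Q)$, so the case $\Sigma=L_Q$ is clear. Otherwise, say $y=\Phi_{QR}(z)$; the other order is symmetric. Since $R$ is not a label of $\Sigma'$, the $e_R$-coordinate gives $\chi(z)\ell(R)\le r$. Hence $\dist(z,L^0)\lesssim r/\ell(Q)$. Now use \eqref{e:thick} and the fact that $\Phi_{QR}=\Phi_Q$ on $L^0$.
\end{proof}

Let $Z_n$ be the union of the blocks all of whose labels belong to $\cC_n$. A bounded set meets only finitely many of these blocks, so $Z_n$ is closed.

\begin{lem}
The spaces $Z_n$ are $d$-regular with uniform constants.
\end{lem}

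\begin{proof}
Let $y$ lie in a block with label $Q$, and let $r<\diam Z_n\lesssim\diam X$. Among the blocks meeting $B(y,r)$, those with a label of size at most $Cr$ have total measure $\lesssim r^d$, by the Carleson condition. If $C$ is large, any two of the others share a label, by Lemma \ref{l:blocks}(2). So there are boundedly many of them, and each contributes $\lesssim r^d$.

For the lower bound, if $r\le C\ell(Q)$ we use the block containing $y$. Otherwise $Q$ has an ancestor $P$ with $\ell(P)\sim r$ such that $B(y,r)$ contains the disjoint blocks $L_R$ with $R\in\cD_n$ and $R\subseteq P$. Their total measure is comparable to $\mu(P)$.
\end{proof}

\subsection{The Poincar\'e inequality}

\begin{lem}
The spaces $Z_n$ are $p$-PI spaces with uniform constants.
\end{lem}

\begin{proof}
Let $u$ be locally Lipschitz on $Z_n$, let $g=\Lip u$, and put
\[
J_r(y)=\sum_{j\in\Z,\ 2^j\le r}2^j\Big(\fint_{B(y,2^j)}g^p\Big)^{1/p}.
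\]
H\"older's inequality and Fubini's theorem give
\begin{equation}\label{e:J}
\fint_{B(y,r)}J_r\lesssim r\Big(\fint_{B(y,2r)}g^p\Big)^{1/p}\lesssim J_{4r}(y).
\end{equation}
By the first inequality, it is enough to prove
\begin{equation}\label{e:pointwise}
|u(y)-u(y')|\lesssim J_{Cr}(y)+J_{Cr}(y'),\qquad r=|y-y'|.
\end{equation}
Let $\Sigma\ni y$ and $\Sigma'\ni y'$ be blocks of $Z_n$.

\smallskip\noindent\textbf{Case 1.} $\Sigma=\Sigma'$. Telescope the Poincar\'e inequality of this block over balls shrinking to $y$ and to $y'$.

\smallskip\noindent\textbf{Case 2.} The blocks are distinct and share a label $Q$. Take $w\in\Sigma\cap L_Q\cap B(y,Cr)$ and $w'\in\Sigma'\cap L_Q\cap B(y',Cr)$. Apply Case 1 to the pairs $(y,w)$, $(w,w')$ and $(w',y')$. Then average over $w$ and $w'$, using Lemma \ref{l:blocks}(3) and \eqref{e:J}.

\smallskip\noindent\textbf{Case 3.} There is no common label. Let $Q,Q'$ be labels of $\Sigma,\Sigma'$, and define $v(R)=u_{L_R}$ on $\cC_n$. A block $\Sigma''$ with label $R$ meets $L_R$ in a set of measure $\gtrsim\ell(R)^d$. The Poincar\'e inequalities of these two blocks give
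\[
|u_{\Sigma''}-v(R)|^p\lesssim\ell(R)^{p-d}\int_{\Sigma''\cup L_R}g^p.
\]
Together with telescoping in $\Sigma$, this yields $|u(y)-v(Q)|\lesssim J_{C\ell(Q)}(y)$. By bounded overlap it also yields
\[
\cE_Av(P)\lesssim\Big(\fint_{B(y,C\ell(P))}g^p\Big)^{1/p}\qquad\text{for every }P\supseteq Q.
\]
The same estimates hold for $y'$ and $Q'$. Since $r\sim D(Q,Q')$, there are $A_0$-neighbours $P\supseteq Q$ and $P'\supseteq Q'$ with $\ell(P)=\ell(P')\sim r$. Sum \eqref{e:scaffold} for $\tilde v$ along the ancestors from $Q$ to $P$, across to $P'$, and down to $Q'$. This gives $|v(Q)-v(Q')|\lesssim J_{Cr}(y)+J_{Cr}(y')$, and \eqref{e:pointwise} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:envelope}]
Pass to a subsequence along which each cube is eventually in $\cC_n$ or eventually not in $\cC_n$. Let $\cC$ consist of the cubes of the first kind, and let $Z$ be the union of $X$ and the blocks with all labels in $\cC$.

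A bounded set meets finitely many blocks of size at least $\ve$, and all smaller blocks lie within $C\ve$ of $X$. Also, $X$ lies within $C\varrho^n$ of $Z_n$. Hence the union of $X$ and all blocks is a proper space, $Z$ is closed, and $Z_n\to Z$ locally in the Hausdorff sense. Along a further subsequence the measures $\mu|_{Z_n}$ converge weakly. The limit is a $d$-regular measure with support $Z$, so it is comparable to $\mu|_Z$. By (P1), $Z$ is a $d$-regular $p$-PI space.

Every ball of $Z$ contains a ball of comparable radius of $X$ or of one block. For integer $d$ the blocks are bi-Lipschitz cubes, so $Z$ is uniformly rectifiable if $X$ is.
\end{proof}

\section{Scaffolds from big pieces}\label{s:BP}

\begin{prop}\label{p:BP}
If $X$ has big pieces of $p$-PI spaces, then for some $A$ it has $(p,A)$-scaffolds of every depth.
\end{prop}

Fix $n$. In this section all cubes have generation at most $n$.

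\subsection{The stopping-time regions}
Fix $x_0\in X$ and let $\cR=\{Q:x_0\in2B_Q\}$. This family has boundedly many cubes in each generation, so it is Carleson. It is closed under taking parents, and every cube is contained in one of its members.

Call the maximal cubes outside $\cR$ \emph{top cubes}. For a top cube $T$, choose a big piece $E_T\subseteq T$ with $\mu(E_T)\gtrsim\mu(T)$, and let
\[
\cT(T)=\{Q\subseteq T:Q\cap E_T\ne\emptyset\}.
\]
Declare the maximal subcubes of $T$ which miss $E_T$ to be top cubes as well, and repeat. The \emph{trees} $\cT(T)$ partition $\cD_{\le n}\setminus\cR$. The sets $E_T$ are disjoint, so the top cubes form a Carleson family.

A tree containing a subcube of $R$ either contains $R$ or has its top cube inside $R$. Therefore
\begin{equation}\label{e:union}
\text{a union of uniformly Carleson families, one from each tree, is Carleson.}
\end{equation}
Let $\cF$ consist of $\cR$, of $\cD_n$, and of those cubes of a tree which have an $A_0$-neighbour outside that tree. It contains every top cube.

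\begin{lem}
The family $\cF$ is Carleson.
\end{lem}

\begin{proof}
The neighbours of cubes in $\cR$ are covered by Lemma \ref{l:carleson}(1). Let $Q\in\cT(T)$ and $Q'\in\cT(T')$ be $A_0$-neighbours, with $T\ne T'$ and $\ell(T)\le\ell(T')$. Then $Q'\not\subseteq T$, since otherwise $T\in\cT(T')$. So either $Q'\supseteq T$, in which case $\ell(Q)\sim\ell(T)$, or $Q'$ is disjoint from $T$. In the latter case $Q$ belongs to the family in Lemma \ref{l:carleson}(2) with $E=X\setminus T$. By \eqref{e:union} the cubes $Q$ form a Carleson family, and hence so do the cubes $Q'$.
\end{proof}

\subsection{Cubes in the model spaces}
Fix a tree $\cT=\cT(T)$, write $E=E_T$, and let $\iota\colon E\to Y$ be the given embedding. Take nested cubes in $Y$ of the generations from that of $T$ to $n$. As $\diam Y\gtrsim\ell(T)$, they satisfy $\mu(I)\sim\ell(I)^d$. For such a cube $I$, choose $a_I\in E$ with $\iota(a_I)$ nearest to $x_I$, and let $\pi I\in\cT$ be the cube of the same generation which contains $a_I$.

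Call $I$ \emph{far} if $\dist(x_I,\iota E)>10\ell(I)$. Children of far cubes are far. Let $\cW$ consist of the maximal cubes which are far or have generation $n$. These partition $Y$, and
\begin{equation}\label{e:whitney}
\ell(W)\sim\min\{\ell(T),\ \varrho^n+\dist(y,\iota E)\}\qquad\text{for }W\in\cW,\ y\in2B_W.
\end{equation}

Let $\cI$ consist of the cubes which are not far, together with their children. It contains every $W\in\cW$ with $\ell(W)<\ell(T)$, and all children of the cubes in $\cI\setminus\cW$. Each $I\in\cI$ has $\dist(x_I,\iota E)\lesssim\ell(I)$, so
\[
|x_{\pi I}-x_{\pi J}|+\ell(I)+\ell(J)\sim|x_I-x_J|+\ell(I)+\ell(J)\qquad\text{for }I,J\in\cI.
\]
Thus $\pi$ has bounded multiplicity on $\cI$, and a subfamily of $\cI$ is Carleson exactly when its image is. For $Q\in\cT$, choose a cube $I_Q$ of the same generation which meets $\iota(Q\cap E)$. Then $I_Q\in\cI$, and $\pi I_Q$ is a $C$-neighbour of $Q$.

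In each $I\in\cI\setminus\cW$ with at least two children, \emph{mark} one child of least measure. Call the cubes of $\cW\cap\cI$ and the cubes $I_Q$ with $Q\in\cF\cap\cT$ \emph{seeds}. Let $\cJ_T\subseteq\cI$ be the smallest family which contains the seeds and contains the unmarked children of each of its members outside $\cW$. Finally, set
\[
\cC=\cF\cup\bigcup_T\pi(\cJ_T).
\]
Note that $\pi W\in\cC$ for all $W\in\cW$, because $\pi W=T$ if $\ell(W)=\ell(T)$.

\begin{lem}
The family $\cC$ is Carleson.
\end{lem}

\begin{proof}
By \eqref{e:union} it suffices to treat one family $\cJ_T$. The seeds are Carleson, since $\cW$ is disjoint and $\cF$ is Carleson. By regularity, a descending chain from a cube $I$ branches within boundedly many steps, and at that point a marked cube of measure $\gtrsim\mu(I)$ is discarded. So the cubes reached from $I$ in $j$ steps through unmarked children have total measure $\lesssim(1-c)^j\mu(I)$, for some $c>0$. A member of $\cJ_T$ inside a given cube is reached in this way from that cube or from a seed inside it. Summing over $j$ and over the seeds finishes the proof.
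\end{proof}

\subsection{Extending functions}
Let $u\colon\cC\to\R$. For the fixed tree, \eqref{e:whitney} provides a partition of unity $\{\phi_W\}_{W\in\cW}$ on $Y$, with $\phi_W$ supported in $2B_W$ and $C/\ell(W)$-Lipschitz. Put $U=\sum_Wu(\pi W)\phi_W$.

If $2B_W$ meets $2B_{W'}$, then $\pi W$ and $\pi W'$ are $C$-neighbours. Indeed, either $W,W'\in\cI$, or both images are subcubes of $T$ of size comparable to $\ell(T)$. For large $A$ we deduce that
\begin{equation}\label{e:U}
|U-u(\pi W)|+\ell(W)\Lip U\lesssim\ell(W)\nabla_Au(\pi W)\qquad\text{on }W.
\end{equation}
Let $I\in\cI$. The cubes $W\in\cW$ meeting a fixed multiple of $B_I$ have size $\lesssim\ell(I)$ and satisfy $D(\pi I,\pi W)\lesssim\ell(I)$, and $\pi$ has bounded multiplicity on them. Hence \eqref{e:U} and the Poincar\'e inequality of $Y$ give, for any fixed $C$ and sufficiently large $A$,
\begin{equation}\label{e:UPI}
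|U_I-U_J|\lesssim\ell(I)\,\cE_Au(\pi I)\qquad\text{for all $C$-neighbours }I,J\in\cI.
\end{equation}

\begin{lem}\label{l:cantor}
There is $A'$ such that $|U_I-u(\pi I)|\lesssim\ell(I)\,\cE_{A'}u(\pi I)$ for all $I\in\cJ_T$.
\end{lem}

\begin{proof}
Denote the left-hand side by $e(I)$. If $I\in\cW$, then $e(I)\lesssim\ell(I)\cE_Au(\pi I)$ by \eqref{e:U}. Otherwise \eqref{e:UPI} gives $e(I)\le e(J)+C\ell(I)\cE_Au(\pi I)$ for each unmarked child $J$. These children cover at least half of $I$, so
\[
e(I)\le C\ell(I)\cE_Au(\pi I)+2\sum_{J}\frac{\mu(J)}{\mu(I)}e(J).
\]
Let $\cJ^j$ be the set of cubes reached from $I$ in $j$ steps. Iterating,
\[
e(I)\lesssim\ell(I)\sum_{j\ge0}(2\varrho)^j\sum_{J\in\cJ^j}\frac{\mu(J)}{\mu(I)}\cE_Au(\pi J).
\]
For fixed $j$, each cube of $\cC$ occurs in boundedly many of the sums defining $\cE_Au(\pi J)$. By H\"older's inequality the inner sum is therefore $\lesssim\cE_{A'}u(\pi I)$. Since $2\varrho<1$, the lemma follows.
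\end{proof}

\begin{proof}[Proof of Proposition \ref{p:BP}]
In each tree define $\tilde u(Q)=U_{I_Q}$ for $Q\in\cT\setminus\cC$. If $Q\in\cT\cap\cC$, there is $I\in\cJ_T$ such that $I$ is a $C$-neighbour of $I_Q$ and $\pi I$ is a $C$-neighbour of $Q$. By Lemma \ref{l:cantor} and \eqref{e:UPI}, after enlarging $A$,
\[
|\tilde u(Q)-U_{I_Q}|\lesssim\ell(Q)\cE_Au(Q)\qquad\text{for all }Q\in\cT.
\]
Another use of \eqref{e:UPI} gives \eqref{e:scaffold} for $A_0$-neighbours in the same tree. Any other two $A_0$-neighbours both belong to $\cF\subseteq\cC$, and for them \eqref{e:scaffold} is trivial.
\end{proof}

\section{Scaffolds from quantitative differentiation}\label{s:greedy}

\begin{prop}\label{p:greedy}
Let $q\in(1,\infty)$ with $q\ge d$, and suppose that $X$ has quantitative differentiation in $\ell^q$. Then for some $p$ and $A$ it has $(p,A)$-scaffolds of arbitrarily large depth.
\end{prop}

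\subsection{The selected cubes}

\begin{constants}
Put $\delta=1/4000$ and $\ve_0=\delta/100$. We shall choose $M_1\ge1$ large in terms of $M(\ve_0)$, and then $\Lambda\ge100$ large. Set $\Lambda'=4C_1\Lambda$ and $N=\lceil M_1\Lambda^d\rceil$. Finally we choose $\tau\in(0,\delta/8)$ and $\eta>0$ small in terms of $N$.
\end{constants}

Call a cube $S$ \emph{rough} for $f$ if $\osc_{\Lambda'B_S}f>\tau\ell(S)$. Fix a generation $n_0$. We define the family $\cS\subseteq\cD_{\le n_0}$ of \emph{selected} cubes one generation at a time, starting with the finest. All cubes of $\cD_{n_0}$ are selected. A larger cube $Q$ is selected if and only if there is a $1$-Lipschitz function $f_Q\colon X\to\R$ such that
\begin{gather}
\osc_{2B_Q}f_Q\ge\delta\ell(Q),\label{e:sel1}\\
m\{S\in\cS:\ell(S)<\ell(Q),\ x_S\in\Lambda'B_Q,\ S\text{ is rough for }f_Q\}\le\eta\,\ell(Q)^d.\label{e:sel2}
\end{gather}

\subsection{The packing estimate}

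\begin{lem}\label{l:packing}
For a suitable choice of the constants, $\cS$ is Carleson, uniformly in $n_0$.
\end{lem}

\begin{proof}
We may discard the generation $n_0$, and the boundedly many cubes with $2\Lambda\ell(S)\ge\diam X$. For each remaining $S$, choose a cube $\hat S\supseteq2\Lambda B_S$ from one of the adjacent systems, with $2\Lambda\ell(S)\le\ell(\hat S)\le2C_1\Lambda\ell(S)$. Then $\diam\hat S\le\Lambda'\ell(S)$.

By colouring a graph of bounded degree, we split these cubes into a number of families depending on $\Lambda$ and $\tau$ but not on $n_0$, each with the following two properties. The cubes $\hat S$ come from a single system. If $S\ne S'$, $\ell(S')\le\ell(S)$ and $\hat S\cap\hat S'\ne\emptyset$, then
\begin{equation}\label{e:sparse}
\Lambda'\ell(S')\le\tau\ell(S).
\end{equation}
In that case $\hat S'$ is a strict descendant of $\hat S$, and we write $S'\prec S$.

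Let $\cA$ be one such family. It suffices to show that $\{\hat S:S\in\cA\}$ satisfies the hypothesis of Lemma \ref{l:carleson}(3) with our $N$. Suppose that this fails for a cube $Q_0$. In the rest of the proof, implicit constants depend only on $d$, $q$ and $C_0$.

\smallskip\noindent\textbf{Step 1: layers and cut-offs.}
Let $\cL_1$ consist of the $\prec$-maximal $S\in\cA$ with $\hat S\subseteq Q_0$. Let $\cL_{j+1}$ consist of the \emph{successors} of the cubes $S\in\cL_j$, meaning the $\prec$-maximal $S'\prec S$. Put $\cL=\cL_1\cup\dots\cup\cL_N$, a finite family. Within a layer the cubes $\hat S$ are disjoint, and those of $\cL_N$ cover more than half of $Q_0$. Since $\mu(\hat S)\sim\Lambda^d\ell(S)^d$,
\[
m(\cL)\lesssim N\Lambda^{-d}\mu(Q_0)\lesssim M_1\mu(Q_0).
\]
Let $\psi(s)$ equal $1$ on $[0,2]$, equal $\log(\Lambda/s)/\log(\Lambda/2)$ on $[2,\Lambda]$, and vanish for $s\ge\Lambda$. Define
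\[
\psi_S(x)=\psi\Big(\frac{|x-x_S|}{\ell(S)}\Big),\qquad
h_S(x)=\frac{\ell(S)\,\mathbf 1_{\hat S}(x)}{\log(\Lambda/2)\max\{\ell(S),|x-x_S|\}}.
\]
Then $h_S\le1$ and
\begin{equation}\label{e:cutoff}
\ell(S)|\psi_S(x)-\psi_S(y)|\le|x-y|\,(h_S(x)+h_S(y)).
\end{equation}
Because $q\ge d$, summing over dyadic annuli gives
\[
\int h_S^q\,d\mu\lesssim(\log\Lambda)^{1-q}\ell(S)^d.
\]

\smallskip\noindent\textbf{Step 2: pruning.}
Remove the following three sets from $\bigcup_{S\in\cL_N}\hat S$, and call the remainder $G$.
\begin{itemize}
\item The set where $\sum_{S\in\cL}h_S^q>1$. Its measure is $\lesssim M_1(\log\Lambda)^{1-q}\mu(Q_0)$.
\item The union over $S\in\cL$ of $\{x\in\hat S:\dist(x,X\setminus\hat S)\le2\tau\ell(S)\}$. By \eqref{e:boundary} its measure is $\lesssim N\tau^\beta\mu(Q_0)$.
\item The union of the cubes $\hat S'$, where $S'$ is a successor of some $S\in\cL$ and is rough for $f_S$. By \eqref{e:sel2} its measure is $\lesssim\Lambda^d\eta\,m(\cL)\lesssim N\eta\,\mu(Q_0)$.
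\end{itemize}
As $q>1$, we can choose $\Lambda$, and then $\tau$ and $\eta$, so that $\mu(G)\ge\mu(Q_0)/4$. Let $\cG=\{S\in\cL:\hat S\cap G\ne\emptyset\}$. Each point of $G$ lies in $N$ of the corresponding cubes $\hat S$, so
\begin{equation}\label{e:gain}
m(\cG)\gtrsim N\Lambda^{-d}\mu(G)\gtrsim M_1\mu(Q_0).
\end{equation}
Moreover,
\begin{equation}\label{e:h}
\|(h_S(x))_{S\in\cG}\|_q\le3\qquad\text{for all }x\in X.
\end{equation}
To see this, let $S'$ be the smallest member of $\cG$ with $x\in\hat S'$, if there is one, and take $z\in\hat S'\cap G$. For $S\succ S'$ we have $|x-z|\le\ell(S)$ by \eqref{e:sparse}, so $h_S(x)\le2h_S(z)$. Also $h_{S'}(x)\le1$, and the other terms vanish.

\smallskip\noindent\textbf{Step 3: flattening.}
Put $\phi_S=\min\{1,\dist(\cdot,X\setminus\hat S)/(\tau\ell(S))\}$. For $S\in\cG$ define
\[
\tilde f_S=f_S-\sum_{S'}\big(f_S-f_S(x_{S'})\big)\phi_{S'},
\]
where $S'$ runs over the successors of $S$ in $\cG$. None of these is rough for $f_S$. So the term indexed by $S'$ is $2$-Lipschitz on $\hat S'$, and it is bounded everywhere by $\min\{\tau\ell(S'),\dist(\cdot,X\setminus\hat S')\}$. The cubes $\hat S'$ are disjoint. Hence $\tilde f_S$ is $3$-Lipschitz and $|\tilde f_S-f_S|\le\delta\ell(S)/8$.

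By \eqref{e:sel1}, choose $a_S,b_S\in2B_S$ with $f_S(b_S)-f_S(a_S)\ge\delta\ell(S)$, and set
\[
g_S=\min\big\{\ell(S),\ \big(\tilde f_S-f_S(a_S)-\delta\ell(S)/2\big)_+\big\}.
\]
This function is $3$-Lipschitz, and
\begin{equation}\label{e:plateau}
g_S(b_S)\ge3\delta\ell(S)/8,\qquad g_S=0\ \text{ on }B(a_S,\delta\ell(S)/4).
\end{equation}
We claim that
\begin{equation}\label{e:flat}
g_S\text{ is constant on }(\Lambda+1)B_{S''}\text{ whenever }S,S''\in\cG\text{ and }S''\prec S.
\end{equation}
Let $S'$ be the successor of $S$ with $\hat S''\subseteq\hat S'$. Then $S'\in\cG$, and it is enough to check that $\phi_{S'}=1$ on the ball in question. If $S''=S'$, this follows from $2\Lambda B_{S'}\subseteq\hat S'$. Otherwise $\hat S''$ has diameter at most $\tau\ell(S')$. It contains a point of $G$, whose distance to $X\setminus\hat S'$ exceeds $2\tau\ell(S')$. So $\phi_{S'}=1$ on all of $\hat S''$.

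\smallskip\noindent\textbf{Step 4: the map into $\ell^q$.}
Let $F=(g_S\psi_S)_{S\in\cG}$. For $x\ne y$ write $r=|x-y|$ and
\[
F_S(x)-F_S(y)=\psi_S(x)\big(g_S(x)-g_S(y)\big)+g_S(y)\big(\psi_S(x)-\psi_S(y)\big).
\]
By \eqref{e:cutoff} and \eqref{e:h}, the second terms have $\ell^q$-norm at most $6r$.

The first term vanishes unless $x\in\Lambda B_S$, and the cubes with this property form a $\prec$-chain. Those with $\ell(S)<r$ contribute at most $\sum\ell(S)\le2r$, by \eqref{e:sparse}. Let $S''$ be the smallest of the others, if there are any. Then $x,y\in(\Lambda+1)B_{S''}$, so by \eqref{e:flat} all larger cubes contribute nothing. The cube $S''$ contributes at most $3r$. Thus $F$ is $11$-Lipschitz.

By \eqref{e:plateau}, the coordinate $F_S/11$ has slope greater than $\ve_0$ on $2B_S$ and slope zero on $B(a_S,\delta\ell(S)/4)$. Hence $F/11$ is not $(K,\ve_0)$-quasi-affine on $B(x,r)$ for any $(x,r)\in S\times[3\ell(S),4\ell(S)]$. These sets are disjoint and lie in $B_{Q_0}\times(0,\ell(Q_0))$. Definition \ref{d:QD} now gives $m(\cG)\lesssim M(\ve_0)\mu(Q_0)$. For large $M_1$ this contradicts \eqref{e:gain}.
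\end{proof}

\subsection{The discrete Poincar\'e inequality}
The constants above are now fixed, and implicit constants may depend on them. Choose $j_0$ with $\varrho^{j_0}\le\tau/10$, and let $n=n_0+j_0$. For $S\in\cS$, let $\cN(S)$ consist of the cubes of size $\varrho^{j_0}\ell(S)$ which meet $\Lambda'B_S$. Fix one \emph{preferred child} of every cube. Let $\cC\subseteq\cD_{\le n}$ be the smallest family which contains all the $\cN(S)$ and the preferred child of each of its members of generation less than $n$.

Then $\cD_n\subseteq\cC$. By Lemmas \ref{l:packing} and \ref{l:carleson}(1), the union of the $\cN(S)$ is Carleson. So is $\cC$, because the masses along a chain of preferred children form a geometric series. Write $\cB(Q,r)=\{R\in\cC:D(Q,R)\le r\}$. For $Q\in\cC$,
\begin{equation}\label{e:reg}
m(\cB(Q,r))\lesssim r^d\ \text{ if }r\ge\ell(Q),\qquad m(\cB(Q,r))\gtrsim r^d\ \text{ if }r\lesssim\diam X.
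\end{equation}
The lower bound comes from $Q$ itself if $r\lesssim\ell(Q)$, and from $\cD_n$ otherwise.

Take $A\ge\max\{A_0,\varrho^{-j_0}\}$ so large that any two cubes of one $\cN(S)$ are $A$-neighbours, and write $\nabla=\nabla_A$. For $u\colon\cC\to\R$ and $t>0$, put
\[
u^\#(Q)=\sup_{R\in\cC\setminus\{Q\}}\frac{|u(Q)-u(R)|}{D(Q,R)},\qquad
\cU_t=\{u^\#>t\},\qquad\cV_t=\cU_{2t}\cup\{\nabla u>t/100\}.
\]

\begin{lem}\label{l:goodlambda}
There is $C_2$ such that $m(\cU_t)\le C_2\,m(\cV_t)$ for all bounded $u$ and all $t>0$.
\end{lem}

\begin{proof}
Let $Q\in\cU_t$. Choose $R$ with $|u(Q)-u(R)|>tr$, where $r=D(Q,R)$. Then $\ell(Q)\le r\le2\|u\|_\infty/t$. By the $5r$-covering lemma and \eqref{e:reg}, it suffices to show that
\begin{equation}\label{e:density}
m(\cV_t\cap\cB(Q,Cr))\ge cr^d
\end{equation}
for a large constant $C$ and a small constant $c$. If $Q$ and $R$ are $A$-neighbours, then $Q\in\cV_t$ and $\ell(Q)\ge r/A$, and we are done. So assume that they are not; then $r>5A\varrho^n\ge5\varrho^{n_0}$. Suppose that \eqref{e:density} fails.

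Follow preferred children from $Q$ down to the first cube $Q'$ with $\ell(Q')\le r/100$, possibly $Q$ itself. For small $c$, the cubes before $Q'$ are too large to lie in $\cV_t$. Hence $|u(Q)-u(Q')|\le tr/50$. By \eqref{e:reg} there is $Q''\in\cB(Q',r/100)\setminus\cV_t$. As $Q''\notin\cU_{2t}$, we have $|u(Q')-u(Q'')|\le tr/50$. Define $R'$ and $R''$ from $R$ in the same way.

The function $u$ is $2t$-Lipschitz on $\cC\setminus\cU_{2t}$. So
\[
h(x)=\inf\{u(S)+2t(|x-x_S|+\ell(S)):S\in\cC\setminus\cU_{2t}\}
\]
is $2t$-Lipschitz on $X$ and satisfies
\begin{equation}\label{e:mcshane}
|h(x)-u(S)|\le2t(|x-x_S|+\ell(S))\qquad\text{for }x\in X,\ S\in\cC\setminus\cU_{2t}.
\end{equation}
Taking $S=Q''$ gives $|h(x_{Q'})-u(Q)|\le3tr/50$, and likewise for $R$. The $1$-Lipschitz function $f=h/2t$ therefore satisfies $|f(x_{Q'})-f(x_{R'})|\ge r/4$.

Let $P$ be the smallest ancestor of $Q$ with $\ell(P)\ge r$, or the top cube $X$ if there is none. Then $P\in\cD_{\le n_0}$, $r\lesssim\ell(P)\le1000r$, and $x_{Q'},x_{R'}\in2B_P$. Thus $\osc_{2B_P}f\ge\delta\ell(P)$.

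If $S\in\cS$ and $\cN(S)$ misses $\cV_t$, then \eqref{e:mcshane} and the bound on $\nabla u$ give $\osc_{\Lambda'B_S}h\le9t\varrho^{j_0}\ell(S)$. So $S$ is not rough for $f$. In other words, $\cN(S)$ meets $\cV_t$ for every selected cube $S$ which is rough for $f$.

If $P$ is selected, this applies to $S=P$. If $P$ is not selected, then \eqref{e:sel2} fails for $P$ and $f$, and it applies to a family of cubes $S$ of mass greater than $\eta\ell(P)^d$. In both cases the families $\cN(S)$ in question lie in $\cB(Q,Cr)$. They have bounded overlap, and their members have size $\varrho^{j_0}\ell(S)$. So \eqref{e:density} holds after all, if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:greedy}]
Choose $p>d$ with $2^p\ge2C_2$. Let $u$ be finitely supported. Then $u^\#$ is bounded and decays like the inverse of the distance to the support, so $u^\#\in L^p(m)$ by \eqref{e:reg}. Integrating Lemma \ref{l:goodlambda} against $pt^{p-1}dt$ gives
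\[
\|u^\#\|_p^p\le\tfrac12\|u^\#\|_p^p+100^pC_2\|\nabla u\|_p^p,
\]
and so $\|u^\#\|_p\lesssim\|\nabla u\|_p$. If $Q\ne R$ and $r=D(Q,R)$, then $|u(Q)-u(R)|\le3ru^\#$ on $\cB(Q,r)$. Hence
\begin{equation}\label{e:morrey}
|u(Q)-u(R)|\lesssim r^{1-d/p}\|\nabla u\|_p.
\end{equation}

Now let $u$ be arbitrary, with $a=u(Q)-u(R)>0$, say. For $\Gamma\ge1$, apply \eqref{e:morrey} to
\[
v=\min\{a,(u-u(R))_+\}\,\Big(1-\frac{D(Q,\cdot)}{\Gamma r}\Big)_+.
\]
We have $\nabla v\le\nabla u+Aa/(\Gamma r)$, and $\nabla v=0$ outside $\cB=\cB(Q,(1+A)\Gamma r)$. Therefore
\[
a\lesssim r^{1-d/p}\|\nabla u\|_{L^p(\cB)}+a\,\Gamma^{d/p-1}.
\]
We fix $\Gamma$ so large that the last term can be absorbed.

For $P\in\cD_{\le n}$, let $P^*=P$ if $P\in\cC$, and otherwise let $P^*$ be a descendant of $P$ in $\cD_n$. Put $\tilde u(P)=u(P^*)$. If $P,P'$ are $A_0$-neighbours, then $P^*$ and $P'^*$ are within $D$-distance $C\ell(P)$ of $P$. Since $p>d$, the last estimate gives \eqref{e:scaffold} with a larger $A$. No constant depends on $n_0$.
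\end{proof}

\section{Quantitative differentiation on subsets of PI spaces}\label{s:QD}

\begin{prop}\label{p:QD}
A $d$-regular subset $X$ of a $d$-regular PI space $Z$ has quantitative differentiation in $\ell^q$ for every $q\in(1,\infty)$.
\end{prop}

We may take the Poincar\'e exponent $p$ of $Z$ larger than $\max\{d,2\}$. Let $\lambda$ be as in (P2), and fix a system of cubes on $Z$. For $0<\sigma<1$, let $\cB_\sigma(Q)$ be the set of balls $B$ in $Z$ with $\lambda B\subseteq Q$ and $\sigma\ell(Q)\le r_B\le\min\{\ell(Q),\diam Z\}$. We say that $Q$ is \emph{$(K,\sigma)$-balanced} for $f$ if
\[
s_f(B')\le Ks_f(B'')+\sigma\qquad\text{for all }B',B''\in\cB_\sigma(Q).
\]

\subsection{Real-valued functions}

\begin{lem}\label{l:scalar}
There is $K$ such that, for each $\sigma$ and each $1$-Lipschitz $f\colon Z\to\R$, the cubes which are not $(K,\sigma)$-balanced for $f$ form a Carleson family, with constant independent of $f$.
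\end{lem}

\begin{proof}
Call a Lipschitz function $h$ \emph{admissible} for $Q$ if $h=f$ off $Q$. Let $e(Q)\in[0,1]$ be the infimum of $\fint_Q(\Lip h)^p$ over admissible $h$. Suppose that $h_R$ is admissible for $R$, for each subcube $R$ of $Q$ of some fixed generation. Then $h=f+\sum_R(h_R-f)$ is admissible for $Q$. By \eqref{e:boundary}, $\Lip h=\Lip h_R$ almost everywhere on $R$. Summing over the children $R$ of $Q$, we obtain $e(Q)\mu(Q)\le\sum_Re(R)\mu(R)$, and therefore
\[
\sum_R(e(R)-e(Q))^2\mu(R)\le\sum_Re(R)^2\mu(R)-e(Q)^2\mu(Q).
\]
The right-hand side telescopes. Consequently, for given $j\in\N$ and $\gamma>0$, every cube $Q$ outside a Carleson family satisfies $|e(R)-e(Q)|\le\gamma$ for all $R\subseteq Q$ at most $j$ generations below $Q$. We show that such a cube is balanced, if $j$ is large and $\gamma$ is small in terms of $\sigma$.

Write $e=e(Q)$. For each $R\subseteq Q$ exactly $j$ generations below $Q$, choose an admissible $h_R$ with $\fint_R(\Lip h_R)^p\le e+2\gamma$. Truncate $h_R$ on $R$ to the interval $[\inf_Rf,\sup_Rf]$. This does not increase $|h_R-f|$, so the function remains Lipschitz and admissible, and its energy does not increase. Let $h$ be the glued function. Then $|h-f|\le2\varrho^j\ell(Q)$.

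Let $B\in\cB_\sigma(Q)$. We have $|s_h(B)-s_f(B)|\le4\varrho^j/\sigma$. Covering $\lambda B$ by the cubes $R$ and using (P2), we get
\begin{equation}\label{e:upper}
s_h(B)^p\lesssim e+\gamma.
\end{equation}
For the reverse bound, take a cube $P\subseteq Q$ contained in $B$ with $\ell(P)\sim r_B$. For small $\theta>0$, put $\phi=\min\{1,\dist(\cdot,Z\setminus P)/(\theta\ell(P))\}$. Suppose that $j$ is so large that $2\varrho^j\ell(Q)\le\theta\ell(P)$. The function equal to $h-\phi\,(h-h(x_P))$ on $P$ and to $f$ elsewhere is admissible for $P$. It is constant where $\dist(\cdot,Z\setminus P)>\theta\ell(P)$. The rest of $P$ is covered by cubes $R$ of total measure $\lesssim\theta^\beta\mu(P)$. Hence
\[
e-\gamma\le e(P)\le C\theta^\beta\big(e+2\gamma+\theta^{-p}s_h(B)^p\big).
\]
Fix $\theta$ with $C\theta^\beta\le1/2$. Then $e\lesssim s_h(B)^p+\gamma$. The constants here and in \eqref{e:upper} do not depend on $\sigma$, $j$ or $\gamma$. Thus, for $B',B''\in\cB_\sigma(Q)$,
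\[
s_f(B')\le Ks_f(B'')+C\gamma^{1/p}+C\varrho^j/\sigma,
\]
and the error is at most $\sigma$ for suitable $\gamma$ and $j$.
\end{proof}

\subsection{Maps into $\ell^q$}
We use two properties of $\ell^q$ for $1<q<\infty$; see \cite{Pi}. It has type $\min\{q,2\}$. Also, with $\bar q=\max\{q,2\}$, its martingales satisfy
\begin{equation}\label{e:cotype}
\sum_i\mathbb E\|Y_{i+1}-Y_i\|^{\bar q}\lesssim\sup_i\mathbb E\|Y_i\|^{\bar q}.
\end{equation}

\begin{lem}\label{l:vector}
Let $F\colon Z\to\ell^q$ be $1$-Lipschitz. The cubes which fail to be $(K,\sigma)$-balanced for some $\xi\circ F$ with $\|\xi\|\le1$ form a Carleson family, with constant independent of $F$.
\end{lem}

\begin{proof}
By density we need only consider finitely supported $\xi$. For $1\le\alpha\le N_0$, let $G^\alpha=(\mathbf D^\alpha F_i)_{i\in\N}$, where $\mathbf D^\alpha$ is a component of the derivative in (P3). Testing against rational $\xi$ shows that $\|G^\alpha\|_q\lesssim1$ almost everywhere. So $\Theta=\sum_\alpha G^\alpha\otimes G^\alpha$ is a bounded measurable map into $\ell^q(\N^2)$. It satisfies
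\[
|\mathbf D(\xi\circ F)|^2=\langle\Theta,\xi\otimes\xi\rangle,\qquad\text{where }\|\xi\otimes\xi\|=\|\xi\|^2.
\]

Fix a cube $Q_0$ and $\gamma>0$. Starting from the top cube $Q_0$, divide its subcubes into trees. Below a top cube $T$, the new top cubes are the maximal $R\subseteq T$ with $\|\Theta_R-\Theta_T\|>\gamma$. Apply \eqref{e:cotype} to the martingale of averages of $\Theta$, sampled at these stopping times. This gives $\sum_T\mu(T)\lesssim_\gamma\mu(Q_0)$.

Fix a top cube $T$. We use Maurey's empirical method. Since $\ell^q(\N^2)$ has type greater than $1$, independent sampling provides $k=k(\gamma)$ points $z_i\in T$ at which $\|G^\alpha(z_i)\|_q\lesssim1$ and
\[
\Big\|\Theta_T-\frac1k\sum_{i=1}^k\Theta(z_i)\Big\|\le\gamma.
\]
Choose $\xi_1,\dots,\xi_{k'}$ in the unit ball, with $k'$ bounded in terms of $\gamma$, such that for every $\xi$ in the unit ball there is $l$ with $|\langle\xi-\xi_l,G^\alpha(z_i)\rangle|^2\le\gamma$ for all $\alpha$ and $i$. For this $l$ and every $R$ in the tree of $T$, the $2$-Lipschitz function $g=(\xi-\xi_l)\circ F$ satisfies
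\[
\fint_R|\mathbf Dg|^2=\langle\Theta_R,(\xi-\xi_l)\otimes(\xi-\xi_l)\rangle\le(N_0+8)\gamma.
\]
By (P2), $s_g(B)\lesssim(\sigma^{-d}\gamma)^{1/p}$ for $B\in\cB_\sigma(R)$. Choose $\gamma$ so that $s_g(B)\le\sigma/(2K+2)$. If $R$ is $(K,\sigma/2)$-balanced for every $\xi_l\circ F$, it is then $(K,\sigma)$-balanced for every $\xi\circ F$. By Lemma \ref{l:scalar}, the other cubes of the tree have total measure $\lesssim_\sigma k'\mu(T)$. Now sum over $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:QD}]
Since $X$ is doubling, a Banach-valued Lipschitz map on $X$ extends to $Z$ with a bounded increase of its Lipschitz constant \cite{LN}. So it is enough to consider restrictions of $1$-Lipschitz maps $F\colon Z\to\ell^q$.

To each $x\in X$ and $r<\diam X$, assign a cube $Q\supseteq B_Z(x,(\lambda+1)r)$ from one of the adjacent systems of $Z$, with $r\le\ell(Q)\lesssim r$. Suppose that $Q$ is $(K,\sigma)$-balanced for every $f=\xi\circ F$ with $\|\xi\|\le1$, and that each point of $Q$ is within $\sigma\ell(Q)$ of $X$. Let $y\in B_X(x,r)$ and $\ve r\le r'\le r$. If $\sigma$ is small in terms of $\ve$, then $B_Z(y,r')$ and $B_Z(y,r'/2)$ belong to $\cB_\sigma(Q)$, and
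\[
s_f(B_X(y,r'))\le s_f(B_Z(y,r')),\qquad s_f(B_Z(y,r'/2))\le2s_f(B_X(y,r'))+C\sigma/\ve.
\]
For small $\sigma$ it follows that $F|_X$ is $(2K,\ve)$-quasi-affine on $B_X(x,r)$.

The assigned cubes which violate one of the two assumptions form a Carleson family in each system, by Lemma \ref{l:vector} and by Lemma \ref{l:carleson}(2) with $E=X$. The pairs $(x,r)$ assigned to one cube $Q$ have outer measure $\lesssim\mu(Q)$. This gives the bound in Definition \ref{d:QD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:UR}]
For fixed $p$, (1) trivially implies (2), and (2) implies (1) by Propositions \ref{p:BP} and \ref{p:envelope}. These two propositions also give the corollary. Proposition \ref{p:QD} shows that (1) implies (3), and (3) contains (4). Finally, (4) implies (1) by Propositions \ref{p:greedy} and \ref{p:envelope}.
\end{proof}

\section{Sharpness of the exponent}\label{s:example}

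In this section we prove Theorem \ref{t:sharp}. As in \cite{BW}, we add shortcuts to a space of Laakso type. We give the metric by an explicit formula.

\subsection{The space}
Let $d>2$. Choose a bounded sequence of integers $n_k\ge2$ with $n_1\cdots n_k\sim4^{k(d-1)}$. Consider the points $x=(t,a)$ of $[0,1]\times\prod_{k\ge1}\{1,\dots,n_k\}$, and let $\nu$ be the product of the uniform probability measures. Put
\[
W_k=4^{-k}(4\Z+1),\qquad W_k'=4^{-k}(4\Z+2),\qquad r_k=k^{-1/d}4^{-k}.
\]
The sets $W_k,W_k'$, $k\ge1$, are pairwise disjoint. Define
\begin{gather*}
\omega_k(x)=\dist(t,W_k),\qquad
\sigma_k(x)=\max\Big\{r_k,\ \dist(t,W_k'),\ \sup_{i>k,\ a_i\ne1}\omega_i(x)\Big\},\\
w_k=\min\{\omega_k,\sigma_k\},
\end{gather*}
where an empty supremum is $0$. For $y=(t',a')$ let
\[
|x-y|=\max\Big\{|t-t'|,\ \sup_k\|w_k(x)e_{a_k}-w_k(y)e_{a_k'}\|_{\ell^1}\Big\}.
\]
Let $X$ be the quotient by this pseudometric. The function $t$ is $1$-Lipschitz on $X$, and each segment $[0,1]\times\{a\}$ is isometrically embedded. If $t\in W_k$, changing the digit $a_k$ does not change the point of $X$.

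A \emph{box} $R$ of generation $j\ge0$ is given by a closed $4$-adic interval $I_R\subseteq[0,1]$ of length $4^{-j}$ and by the digits $a_1,\dots,a_j$. It has $\nu(R)\sim4^{-jd}$. Since $\omega_k\le2\cdot4^{-k}$, it has diameter at most $2\cdot4^{-j}$. In particular $X$ is compact and $\diam X\le2$, and the segments give $s_t(B)\ge1/4$ for $r_B\le2$. Two distinct boxes of generation $j$ are \emph{adjacent} if their distance is at most $4^{-j}/10$.

\begin{lem}\label{l:adjacent}
Let $R,R'$ be adjacent boxes of generation $j$. Then $I_R$ and $I_{R'}$ have a common endpoint $t_0\in4^{-k}\Z\setminus4^{1-k}\Z$, for some $1\le k\le j$, such that one of the following holds.
\begin{enumerate}
\item The boxes have the same digits.
\item $t_0\in W_k$, and only their $k$-th digits differ.
\item $t_0\in W_k'$, only their $k$-th digits differ, and $a_i=1$ for $k<i\le j$.
\end{enumerate}
In particular, $R$ and $R'$ lie in the same box of generation $k-1$.
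\end{lem}

\begin{proof}
If the digits agree, then the intervals are consecutive and (1) holds. Otherwise take $x\in R$ and $y\in R'$ with $|x-y|\le4^{-j}/10$, and $k\le j$ with $a_k\ne a_k'$. Then $w_k(x)\le4^{-j}/10$. So $t$ is within $4^{-j}/10$ of a point $t_0\in W_k\cup W_k'\subseteq4^{-j}\Z$, which must be an endpoint of both intervals. As $t$ determines $t_0$ and $t_0$ determines $k$, only one digit differs. If $t_0\in W_k'$, then $\omega_i(x)>4^{-j}/10$ for all $i\le j$. Hence $\sigma_k(x)\le4^{-j}/10$, which forces $a_i=1$ for $k<i\le j$.
\end{proof}

Each box is thus adjacent to boundedly many others. It follows that the image of $\nu$ in $X$ is a $d$-regular measure. So $X$ is $d$-regular, and this image is comparable to $\mu$.

\subsection{The Dorronsoro estimate}

\begin{proof}[Proof of Theorem \ref{t:sharp}\textup{(1)}]
For a box $R$, let $F_R(t)$ be the mean of $F(t,a)$ over the sequences $a$ which begin with the digits of $R$. Let $A_R$ be the affine function of $t$ which agrees with $F_R$ at the endpoints of $I_R$, and let $v_R$ be its derivative. Then $\|v_R\|\le1$, and $v_R$ is the mean of $v_{R'}$ over the children $R'$ of $R$. Put $\Delta(R)=\max_{R'}\|v_{R'}-v_R\|$. By \eqref{e:cotype},
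\begin{equation}\label{e:Delta}
\sum_{P\subseteq R}\Delta(P)^{\bar q}\nu(P)\lesssim\nu(R).
\end{equation}

If $P'$ is a child of a box $P$ of generation $i$, then
\begin{equation}\label{e:step}
\|A_{P'}-A_P\|\le2\cdot4^{-i}\Delta(P)\qquad\text{on }I_{P'}.
\end{equation}
Indeed, for each value $b$ of the digit $a_{i+1}$, the four functions $A_{P'}-A_P$ join up to a $\Delta(P)$-Lipschitz function $h_b$ on $I_P$. All the $h_b$ agree at the point of $W_{i+1}\cap I_P$, and their mean over $b$ vanishes at the endpoints of $I_P$. This proves \eqref{e:step}.

Fix a generation $j_0$ and a union $U$ of boundedly many boxes of that generation. Sums below run over boxes of generations $j\ge j_0$ inside $U$. For a box $R$, and for a pair $R,R'$ of adjacent boxes, of generation $j$, put
\[
\alpha(R)=4^j\Big(\fint_R\|F-A_R\|^{\bar q}d\nu\Big)^{1/\bar q},\qquad
\alpha(R,R')=4^j\sup_{I_R\cup I_{R'}}\|A_R-A_{R'}\|.
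\]
A ball centred in $R$ of radius $r\in(4^{-j-1}/10,4^{-j}/10]$ is covered by $R$ and the adjacent boxes. We use $A_R$ as the competitor in $\Omega_F$ on this ball. Also $\Omega_F\le1$, which takes care of boundedly many top scales. It is therefore enough to prove
\begin{equation}\label{e:alpha}
\sum_R\alpha(R)^{\bar q}\nu(R)+\sum_{R,R'}\alpha(R,R')^{\bar q}\nu(R)\lesssim4^{-j_0d}.
\end{equation}

For almost every $x$, let $P_i(x)$ be the box of generation $i$ containing $x$. Then $A_{P_i(x)}(t)\to F(x)$. By \eqref{e:step} and Jensen's inequality,
\[
\alpha(R)^{\bar q}\nu(R)\lesssim\sum_{i\ge j}4^{j-i}\int_R\Delta(P_i(x))^{\bar q}\,d\nu(x).
\]
Together with \eqref{e:Delta}, this bounds the first sum in \eqref{e:alpha}.

Now let $R,R'$ be adjacent, with $t_0$ and $k$ as in Lemma \ref{l:adjacent}, and let $R_i,R_i'$ be their ancestors of generation $i$. Put $\Delta'=\Delta+1$ on boxes of generation $j_0$, and $\Delta'=\Delta$ on the others. Let $\kappa=1$ in cases (1) and (2) of the lemma, and $\kappa=4$ in case (3). We claim that
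\begin{equation}\label{e:pair}
\alpha(R,R')\lesssim\sum_{i=i_0}^j\kappa^{j-i}\big(\Delta'(R_i)+\Delta'(R_i')\big),\qquad i_0=\max\{k-1,j_0\}.
\end{equation}
We have $\alpha(R,R')\le\|v_R-v_{R'}\|+4^j\|A_R(t_0)-A_{R'}(t_0)\|$, and the second term vanishes in cases (1) and (2). Telescope the remaining terms back to generation $i_0$, using \eqref{e:step} for the second. If $i_0=k-1$, the two ancestors coincide. Otherwise $i_0=j_0$. Their slopes then differ by at most $2$, and their values at $t_0$ differ by $\lesssim4^{-j_0}$ because $F$ is Lipschitz. These errors are accounted for by $\Delta'$, and \eqref{e:pair} follows.

A box $P$ of generation $i$ occurs in \eqref{e:pair} only when $k\le i+1$. This leaves at most five choices of $t_0\in I_P$. So $P$ occurs for $\lesssim4^{l(d-1)}$ pairs of generation $i+l$. It occurs for only boundedly many pairs of type (3) in that generation, since their digits after the $(i+1)$-st are prescribed. By H\"older's inequality, the second sum in \eqref{e:alpha} is therefore
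\[
\lesssim\sum_P\Delta'(P)^{\bar q}\nu(P)\sum_{l\ge0}(1+l)^{2\bar q}\big(4^{-l}+4^{(\bar q-d)l}\big).
\]
The series converges because $\bar q<d$, and \eqref{e:Delta} completes the proof of \eqref{e:alpha}.

Finally, $F-tv-w$ is $2$-Lipschitz when $\|v\|\le1$. So if $\Omega_F(x,3r)$ is small, then $F$ is uniformly close to some $tv+w$ on $B(x,2r)$, relative to $r$. The slope of $t$ lies in $[1/4,2]$, so Chebyshev's inequality gives quantitative differentiation with $K=8$.
\end{proof}

\subsection{Non-embeddability}

\begin{proof}[Proof of Theorem \ref{t:sharp}\textup{(2)}]
An embedding would give condition (2) of Theorem \ref{t:main}. It therefore suffices to show that quantitative differentiation fails in $\ell^{2d}$.

Let $f_k(x)=k^{-1/d}\omega_k(x)$ if $a_k=1$, and $f_k(x)=0$ otherwise. Then $f_k\le\min\{\omega_k,2r_k\}\le2w_k$. Let $r=|x-y|$. If $a_k=a_k'$, then $|f_k(x)-f_k(y)|\le k^{-1/d}r$. If $a_k\ne a_k'$, then $|f_k(x)-f_k(y)|\le2\min\{r,4^{-k}\}$. By Lemma \ref{l:adjacent}, the latter case occurs for at most one $k$ with $4^{-k}\ge10r$. Hence $F=c\,(f_k)_k$ is a $1$-Lipschitz map from $X$ to $\ell^{2d}$, for some $c>0$.

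Fix $k\ge2$. Each box of generation $k-1$ contains one point $x=(t,a)$ with $t\in W_k'$ and $a_i=1$ for all $i\ge k$. Let $y$ be obtained from $x$ by changing $a_k$ to $2$. This changes none of the $w_i$, because $\dist(t,W_i')\ge4^{-k}=\omega_k(x)$ for $i<k$. Also $w_k(x)=w_k(y)=r_k$. Therefore
\[
|x-y|=2r_k,\qquad f_k(x)=r_k,\qquad f_k=0\ \text{ on }B(y,r_k/2).
\]
So there is a fixed $\ve>0$ such that, whatever $K$ is, $F$ is not $(K,\ve)$-quasi-affine on $B(z,r)$ for $(z,r)\in B(x,r_k)\times[3r_k,4r_k]$. As $k$ and $x$ vary, these sets have bounded overlap. Their total measure is comparable to
\[
\sum_{k\ge2}4^{kd}r_k^d=\sum_{k\ge2}\frac1k=\infty.\qedhere
\]
\end{proof}

\end{document}
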